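\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\csp}[1]{\textsc{Max $#1$-CSP$_R$}}
\newcommand{\opt}{\mathrm{opt}}

\title{Beating the Cube-Root Approximation for \textsc{Max 2-CSP$_R$}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An instance of \csp{2} has $n$ variables, each taking one of $R$ values, and a weighted collection of constraints on pairs of variables. We want to satisfy as much weight as possible. The problem contains \textsc{Label Cover} and, up to a constant factor, \textsc{Densest $k$-Subgraph}. Its approximability is understood when $R$ is a constant. When $R$ may be polynomial in $n$, the best approximation ratio known to us is $\Omega(N^{-1/3})$, where $N=nR$. It was obtained in 2009 by Charikar, Hajiaghayi and Karloff.

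We give, for every $\eps>0$, a deterministic polynomial-time algorithm with ratio $\Omega(N^{-(2-\sqrt3)-\eps})$, where $2-\sqrt3<0.268$. It makes no assumption on the constraints, the constraint graph or the value of the optimum. Any exponent below $1/4$ would improve on the algorithm of Bhaskara et al.\ for \textsc{Densest $k$-Subgraph}, so our result removes more than three quarters of the gap between the exponents of the two problems.

We also obtain the ratio $\Omega(R^{-(k-2)}N^{-(2-\sqrt3)-\eps})$ for \csp{k} with any $k\ge3$.
\end{abstract}

\setlength{\parindent}{0pt}
\setlength{\parskip}{6pt plus 2pt minus 1pt}

\section{Introduction}

In \csp{k} we must give each of $n$ variables a value from $[R]=\{1,\dots,R\}$. Each constraint looks at $k$ of the variables, and we want the total weight of the satisfied constraints to be as large as possible. An algorithm has ratio $\rho\le1$ if it always achieves at least $\rho$ times the optimum. We write $N=nR$ for the number of variable--value pairs.

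For constant alphabets, the best ratio is now known quite precisely. Kindler, Kolla and Trevisan~\cite{KKT15} achieved $\Omega(\log R/R)$ for $k=2$, matching the Unique Games hardness of~\cite{KKMO07}. Manurangsi, Nakkiran and Trevisan~\cite{MNT} extended the algorithm to the ratio $\Omega(\log R/R^{k-1})$ for every $k$, and proved that this is optimal up to a power of $\log R$ when $k$ is fixed. The work of Khot and Saket~\cite{KS15} shows that it is optimal up to a factor depending only on $k$; see the journal version of~\cite{MNT}. The case $k\ge R$ was settled in~\cite{MM14,Chan13}. More recent papers determine the leading constant for $R=2$~\cite{Bak26,Mak26} and prove nearly optimal hardness for almost satisfiable instances~\cite{MZ25}.

Much less is known when the alphabet grows with the instance, even for $k=2$. This is the regime in which \csp{2}, and its special case \textsc{Label Cover}, serves as a starting point for proving large inapproximability factors. Parallel repetition~\cite{Raz98} rules out the ratio $2^{-(\log N)^{1-\eps}}$ unless NP has quasi-polynomial algorithms, and the true ratio is conjectured to be polynomially small.

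On the algorithmic side, the ratios $\Omega(1/R)$ and $\Omega(1/n)$ are elementary, and the better of them is $\Omega(N^{-1/2})$; see Peleg~\cite{Pel07}. Charikar, Hajiaghayi and Karloff~\cite{CHK11} improved this to $\Omega(N^{-1/3})$. The later progress that we know of concerns restricted instances. Manurangsi and Moshkovitz obtained $N^{-1/4}$ for satisfiable projection games~\cite{MMo17} and $N^{-\eps}$ for satisfiable dense instances~\cite{MMo15}. Chlamt\'a\v{c}, Manurangsi, Moshkovitz and Vijayaraghavan~\cite{CMMV17} obtained about $N^{-0.233}$ for satisfiable projection games, and better ratios in semi-random models. Our main result improves the ratio for all instances.

\begin{theorem}[Main Theorem]\label{thm:main}
For every fixed $\eps>0$, there is a deterministic polynomial-time algorithm for \csp{2} with ratio
\[
\Omega\bigl(N^{-(2-\sqrt3)-\eps}\bigr),\qquad N=nR .
\]
\end{theorem}

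\begin{figure}[h]
\centering
\begin{tabular}{l|c|c}
Problem & Ratio & Reference\\ \hline
\csp{2} & $N^{-1/2}$ & \cite{Pel07}\\
\csp{2} & $N^{-1/3}$ & \cite{CHK11}\\
Satisfiable projection games & $N^{-0.233}$ & \cite{CMMV17}\\
\textsc{Densest $k$-Subgraph} on $N$ vertices & $N^{-1/4-\eps}$ & \cite{BCCFV10}\\ \hline
\csp{2} & $N^{-0.268}$ & Theorem~\ref{thm:main}
\end{tabular}
\caption{Polynomial-time ratios, with lower-order factors suppressed. The third and fourth rows concern special cases of \csp{2}. Theorem~\ref{thm:main} beats $1/R$, $1/n$ and $N^{-1/3}$ simultaneously whenever $n^{0.37}\le R\le n^{2.7}$.}
\end{figure}

The theorem applies in particular to \textsc{Label Cover} and \textsc{Max-Rep}, whatever the value of the instance. The proof also allows each variable its own alphabet, with $N$ the sum of the alphabet sizes.

The natural target is the exponent $1/4$. Given an instance of \textsc{Densest $k$-Subgraph} on $N$ vertices, split the vertices at random into $k$ groups of nearly equal size and make each group a variable. This standard reduction loses only a constant factor. Hence an exponent below $1/4$ for \csp{2} would improve on the algorithm of Bhaskara, Charikar, Chlamt\'a\v{c}, Feige and Vijayaraghavan~\cite{BCCFV10}. We do not reach $1/4$. Section~\ref{sec:open} identifies the one step at which our analysis loses against it.

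Combining Theorem~\ref{thm:main} with the arity extension lemma of~\cite{MNT} gives the following.

\begin{theorem}\label{thm:k}
For every fixed $\eps>0$, there is a randomized polynomial-time algorithm for \csp{k}, for all $k\ge3$, with expected ratio $\Omega\bigl(R^{-(k-2)}N^{-(2-\sqrt3)-\eps}\bigr)$.
\end{theorem}

\subsection{Summary of Techniques}

We view an instance as a bipartite graph on the $N$ variable--value pairs. We look for a set of vertices that induces many edges and contains at most one vertex of each variable. The algorithm generates polynomially many subgraphs by guessing edges, taking neighborhoods and sorting by degree. It rounds each subgraph by choosing vertices independently. If this gives a partial assignment with enough edges per variable, it keeps the assignment and repeats on the other variables.

These operations are of the kind used for \textsc{Densest $k$-Subgraph} in~\cite{FKP01,BCCFV10}, but we need a different analysis. The argument of~\cite{BCCFV10} follows a fixed schedule of operations, modelled on a random graph. Whenever the input departs from that model, the argument finds a small dense subgraph and stops. For us such a subgraph may be worthless, because it may consist of many values of a few variables.

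We follow instead a generated subgraph $\Gamma$ together with a piece $F\subseteq\Gamma$ of the optimal solution. Taking logarithms to base $N$, we describe them by four quantities:
\begin{itemize}
\item $a$, the degree of $F$;
\item $c$, the amount by which the degree of $\Gamma$ exceeds that of $F$;
\item $J$, the sparsity of $F$;
\item $I$, the amount by which $\Gamma$ is sparser than $F$.
\end{itemize}
Their sum is the logarithm of the number of vertices on one side of $\Gamma$, so it is at most $1$. Suppose the algorithm fails to achieve the ratio $N^{-A}$. Then at the start both $a$ and $I$ are at least about $A$. It remains to bound $J+c$ from below.

Fix an exchange rate $\kappa>0$. Call $(\Gamma,F)$ \emph{stable} if we cannot pass to a smaller subgraph in which each unit lost from $a$ is compensated by $\kappa$ units removed from $c$. Our Main Lemma says that in a stable pair, no subgraph can isolate the vertices of $F$ at a rate better than $\kappa$. To prove it, we take repeated neighborhoods of a set that does better. Stability forces its advantage to grow at every step, which cannot go on for long.

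We then lower $\kappa$ gradually from a large constant to a small one, restoring stability each time. At the end $I$ is at most about $0$. Rounding would succeed if $I$ fell faster than $a$, so $a$ must fall by about $A$ along the way. At rate $\kappa$, a unit drop in $a$ removes at least $\kappa$ from $c$. By the Main Lemma, a unit drop in $I$ removes at least $1/\kappa$ from $J$. Since $\kappa+1/\kappa\ge2$, this suggests $J+c\ge2A$, and hence $A\le1/4$. The chain of stable pairs is analogous to a Harder--Narasimhan filtration~\cite{HN75}, although we use no result from that theory.

In fact $a$ and $c$ have one value for each side of the graph, and the two sides may lose degree at different times. An elementary inequality shows that this lowers the bound from $2A$ to no less than $\sqrt3A$. We obtain $(2+\sqrt3)A\le1$, which is the exponent of the theorem.

\subsection{Organization of the Paper}

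Section~\ref{sec:prelim} sets up notation and states three elementary lemmas, which are proved in Appendix~\ref{sec:app}. Section~\ref{sec:alg} describes the algorithm and proves Theorem~\ref{thm:main}. Section~\ref{sec:k} deduces Theorem~\ref{thm:k}. Section~\ref{sec:open} lists open questions.

\section{Preliminaries}\label{sec:prelim}

From now on $\log$ means the logarithm to base $N$, and $\log_2$ is the binary logarithm. The accuracy $\eps$ is fixed and $N$ is large in terms of $\eps$; smaller instances are solved by exhaustive search. We write $p\lesssim q$ if $p\le q+o(1)$, where the error tends to $0$ as $N\to\infty$ at a rate depending only on $\eps$. We write $p\approx q$ if $p\lesssim q$ and $q\lesssim p$. Every argument below combines a number of such estimates that is bounded in terms of $\eps$.

\subsection{\csp{k}}

\begin{definition}
An instance of \csp{k} consists of $n$ variables and a list of constraints. A constraint has a positive weight, a scope of $k$ distinct variables, and a predicate $[R]^k\to\{0,1\}$ given by its truth table. The value of an assignment is the total weight of the constraints that it satisfies.
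\end{definition}

\subsection{Label-Extended Graphs}

A \emph{vertex} is a pair consisting of a variable and a value for it. A set of vertices is \emph{consistent} if it has at most one vertex of each variable.

Suppose that the variables have been divided into side $1$ and side $2$. A \emph{graph} is a set of edges, each joining a vertex on side $1$ to a vertex on side $2$. For a graph $\Gamma$ we use the following notation.
\begin{itemize}
\item $V_i(\Gamma)$ is the set of vertices on side $i$ that touch an edge of $\Gamma$.
\item $\Gamma[S]$ is the set of edges of $\Gamma$ that touch the vertex set $S$.
\item $\opt(\Gamma)$ is the largest number of edges of $\Gamma$ inside a consistent set.
\item If $\Gamma\neq\emptyset$, then $e(\Gamma)=\log|\Gamma|$ and $v_i(\Gamma)=\log|V_i(\Gamma)|$.
\end{itemize}
We call $\Gamma$ consistent if $V_1(\Gamma)\cup V_2(\Gamma)$ is consistent.

\begin{lemma}\label{lem:reduce}
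Suppose that a deterministic polynomial-time algorithm finds, in any graph $G$ as above, a consistent set containing at least $\rho\cdot\opt(G)$ edges of $G$. Then \csp{2} has a deterministic polynomial-time algorithm with ratio $\Omega(\rho/(\log_2N)^2)$.
\end{lemma}

\subsection{Regular Graphs}

Let $b=\lfloor\log_2N\rfloor+1$ and $\Lambda=8b^5$, so that $\log\Lambda\approx0$. The \emph{list} of a variable in $\Gamma$ is the set of its vertices that touch an edge of $\Gamma$.

\begin{definition}
A nonempty graph $\Gamma$ is \emph{regular} if the following hold on each side $i$.
\begin{enumerate}
\item The degrees of any two vertices of $V_i(\Gamma)$ differ by a factor of at most $\Lambda$.
\item Every list has size at most $\Lambda$ times the average size of the nonempty lists on that side.
\end{enumerate}
\end{definition}

The next lemma is a variant of a standard decomposition into nearly uniform pieces; compare~\cite{ANSTV07}.

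\begin{lemma}\label{lem:partition}
Every graph can be partitioned into at most $\Lambda$ regular graphs in deterministic polynomial time.
\end{lemma}

We fix the procedure of Lemma~\ref{lem:partition} and call its outputs the \emph{parts} of the graph.

\subsection{Pairs and Their Parameters}

\begin{definition}
A \emph{pair} is $P=(\Gamma,F)$, where $F\subseteq\Gamma$ are regular graphs and $F$ is consistent. For $i\in\{1,2\}$, its parameters are
\begin{align*}
h_i&=v_i(F), & g_i&=v_i(\Gamma)-v_i(F),\\
a_i&=e(F)-v_i(F), & c_i&=e(\Gamma)-v_i(\Gamma)-a_i,\\
J&=v_1(F)+v_2(F)-e(F), & I&=v_1(\Gamma)+v_2(\Gamma)-e(\Gamma)-J .
\end{align*}
\end{definition}

Parameters of a pair $P'$ are written $h_i',g_i'$, and so on. The algorithm will know $\Gamma$, while $F$ is used only in the analysis. The average degrees of $F$ and $\Gamma$ on side $i$ are $N^{a_i}$ and $N^{a_i+c_i}$. Directly from the definitions,
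\begin{equation}\label{eq:ident}
h_{3-i}=J+a_i,\qquad g_{3-i}=I+c_i,\qquad J+I+a_i+c_i=v_{3-i}(\Gamma)\le1 .
\end{equation}
The numbers $h_i,g_i,a_i,J$ lie in $[0,1]$, and $c_i\le1$.

A subgraph of a regular graph has, on each side, average degree at most $\Lambda$ times that of the whole graph. In particular $c_i\gtrsim0$. For the same reason, if $P'=(\Gamma',F')$ is a pair with $\Gamma'\subseteq\Gamma$ and $F'\subseteq F$, then
\begin{equation}\label{eq:mono}
a_i'\lesssim a_i\qquad\text{and}\qquad a_i'+c_i'\lesssim a_i+c_i .
\end{equation}

Let $\emptyset\ne F_0\subseteq\Gamma_0$ be graphs, not necessarily regular, with $F_0$ consistent. Choose a part $\Gamma$ of $\Gamma_0$ containing the most edges of $F_0$, and then a largest part $F$ of $F_0\cap\Gamma$. We call the pair $(\Gamma,F)$ a \emph{regularization} of $(\Gamma_0,F_0)$. It satisfies $|F|\ge|F_0|/\Lambda^2$, so $e(F)\approx e(F_0)$.

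\subsection{An Inequality for Monotone Functions}

The constant $\sqrt3$ comes from the following lemma.

\begin{lemma}\label{lem:ineq}
Let $B,C>0$. Let $U_1,U_2:(0,\infty)\to[0,B]$ be nonincreasing step functions with finitely many steps, each with integral at most $C$. Then
\[
\int_0^\infty\frac{B-\max\{U_1(\kappa),U_2(\kappa)\}}{\kappa^2}\,d\kappa\ \ge\ \frac{3B^2}{4C}.
\]
\end{lemma}

\section{Approximation Algorithm for \csp{2}}\label{sec:alg}

We first give a procedure that looks for a good partial assignment (Subsection~\ref{sec:search}). We prove the Main Lemma in Subsection~\ref{sec:stable}, and use it in Subsection~\ref{sec:chain} to show that the procedure succeeds. Subsection~\ref{sec:global} assembles the partial assignments.

\subsection{Parameters}\label{sec:params}

We may assume that $\eps\le1/100$. The following constants depend only on $\eps$.
\begin{itemize}
\item Target exponent: $A=2-\sqrt3+5\eps$.
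\item Exchange rates: $\kappa_t=\eps^{-1}(1+\eps)^{-t}$ for $0\le t\le K$, where $K$ is the least integer with $\kappa_K\le\eps$. Thus $\kappa_K\ge\eps/2$.
\item Tolerances: $\eta=\eps^2/(100K)$ and $\xi=\eta^2$.
\item Lengths: $M=\lceil2/\xi\rceil$, $m_K=M+2$, and $m_t=M+\lceil4m_{t+1}/\eta\rceil$ for $0\le t<K$.
\item Total length: $m^*=3+\sum_{t=0}^K\lceil4m_t/\eta\rceil$.
\end{itemize}
We also fix a rational number $\theta$, of $O(\log_2N)$ bits, with $N^{-A}/2\le\theta\le N^{-A}$.

\subsection{Searching for a Profitable Set}\label{sec:search}

Let $G$ be a graph, and let $\Delta_1,\Delta_2$ be positive integers. The \emph{price} of a consistent set $W$ is $\Delta_1|W_1|+\Delta_2|W_2|$, where $W_i$ is the set of vertices of $W$ on side $i$. The \emph{profit} of $W$ is the number of edges of $G$ inside $W$, minus $\theta$ times its price. We call $W$ \emph{profitable} if its profit is positive.

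\begin{definition}
A graph $\Gamma'$ is \emph{$m$-derivable} from $\Gamma$ if there is a sequence $\Gamma=\Gamma_0,\Gamma_1,\dots,\Gamma_\ell=\Gamma'$ with $\ell\le m$, in which each $\Gamma_j$ with $j\ge1$ is either
\begin{itemize}
\item a single edge of $\Gamma$, or
\item a part of $\Gamma_p[V_i(\Gamma_q)]$, for some $p,q<j$ and $i\in\{1,2\}$.
\end{itemize}
A pair $(\Gamma',F')$ is an \emph{$m$-descendant} of a pair $(\Gamma,F)$ if $\Gamma'$ is $m$-derivable from $\Gamma$ and $F'\subseteq F$.
\end{definition}

Every graph derivable from $\Gamma$ is a subgraph of $\Gamma$. Derivations can be concatenated, and their lengths add. Each step has at most $N^2+2m^2\Lambda$ choices, so for constant $m$ the $m$-derivable graphs can be listed in time $N^{O(m)}$.

The procedure $\textsc{Search}(G,\Delta_1,\Delta_2)$ does the following for every nonempty $\Gamma$ that is $m^*$-derivable from $G$, and for all $s_1,s_2\in[n]$.
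\begin{enumerate}
\item Put $p_i=s_i/(\Lambda|V_i(\Gamma)|)$. If some list of $\Gamma$ on side $i$ has more than $1/p_i$ vertices, move on to the next choice.
\item Consider the following random consistent set. Independently, each variable on side $i$ selects at most one vertex from its list in $\Gamma$, each vertex with probability $p_i$.
\item By the method of conditional expectations, compute a consistent set whose profit is at least the expected profit of this random set. If it is profitable, return it.
\end{enumerate}
The procedure fails if no choice returns a set. It runs in time $N^{O(m^*)}$.

\begin{lemma}[Rounding]\label{lem:round}
Suppose that $\textsc{Search}(G,\Delta_1,\Delta_2)$ fails. Then every pair $(\Gamma,F)$ with $\Gamma$ $m^*$-derivable from $G$ satisfies
\[
I+\max_{i}\,(\log\Delta_i-a_i)\ \gtrsim\ A .
\]
\end{lemma}

\begin{proof}
Take $s_i=|V_i(F)|$. Since $F$ is consistent, at least $s_i$ variables on side $i$ have nonempty lists in $\Gamma$. By regularity, every such list has size at most $\Lambda|V_i(\Gamma)|/s_i=1/p_i$. So this choice passes the first step.

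We have $p_i=N^{-g_i}/\Lambda$ and $I=g_1+g_2-e(\Gamma)+e(F)$. The expected number of edges inside the random set is therefore at least
\[
p_1p_2|\Gamma|=\Lambda^{-2}N^{-I}|F| .
\]
Put $\mu=\max_i(\log\Delta_i-a_i)$. The expected price is
\[
\sum_i\frac{\Delta_is_i}{\Lambda}=\frac{|F|}{\Lambda}\sum_i\Delta_iN^{-a_i}\le\frac{2N^{\mu}|F|}{\Lambda}.
\]
The expected profit is not positive, because the procedure fails. Hence $N^{-I}\le2\Lambda N^{\mu-A}$, which is the claim.
\end{proof}

Stars are the simplest descendants, and we record their parameters.

\begin{lemma}[Stars]\label{lem:star}
For every pair $P$ and every side $i$, there is a $2$-descendant $P'$ of $P$ with
\[
I'=J'=0,\qquad a'_{3-i}=0,\qquad a_i'\approx a_i,\qquad c_i'\lesssim c_i .
\]
\end{lemma}

\begin{proof}
Let $P=(\Gamma,F)$. Choose an edge of $F$, and let $w$ be its endpoint on side $i$. Let $P'=(\Gamma',F')$ be a regularization of $(\Gamma[\{w\}],F[\{w\}])$. It is a $2$-descendant: the derivation takes the edge and then one part.

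Both $\Gamma'$ and $F'$ are stars with center $w$, so $I'=J'=a'_{3-i}=0$. Since $F$ is regular, $a_i'=e(F')\approx a_i$. The last claim follows from~\eqref{eq:mono}.
\end{proof}

\subsection{Stable Pairs}\label{sec:stable}

Fix $0<\kappa\le1/\eps$. For a pair $P$ define $r_i=\kappa a_i-c_i$.

\begin{definition}
A pair $P=(\Gamma,F)$ is \emph{$(\kappa,m)$-stable} if it has no $m$-descendant $P'=(\Gamma',F')$ with
\begin{equation}\label{eq:unstable}
e(\Gamma')\le e(\Gamma)-\eta/2,\qquad r_1'\ge r_1-\xi,\qquad r_2'\ge r_2-\xi .
\end{equation}
\end{definition}

\begin{lemma}\label{lem:stabilize}
Every pair $P$ has a $\lceil4m/\eta\rceil$-descendant $P'$ that is $(\kappa,m)$-stable and satisfies
\[
c_i-c_i'\ \ge\ \kappa(a_i-a_i')-4\eta\qquad\text{for }i=1,2 .
\]
\end{lemma}

\begin{proof}
While the current pair is not stable, replace it by an $m$-descendant satisfying~\eqref{eq:unstable}. Since $e(\Gamma)\in[0,2]$, there are at most $4/\eta$ replacements. In total each $r_i$ decreases by at most $4\xi/\eta=4\eta$, and this is the stated inequality.
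\end{proof}

Stability refers to degrees. The next lemma turns it into a statement about numbers of vertices.

\begin{lemma}[Main Lemma]\label{lem:main}
Let $P$ be $(\kappa,m+M)$-stable. Then every $m$-descendant $P'$ of $P$ satisfies
\[
g_i-g_i'\ \le\ \kappa(h_i-h_i')+\eta\qquad\text{for }i=1,2 .
\]
\end{lemma}

The proof has the following outline. Call $(g_i-g_i')-\kappa(h_i-h_i')$ the \emph{advantage} of $P'$ on side $i$. Suppose the advantage on side $1$ is large. Keep all edges of $P$ that touch side $1$ of $P'$, and call the result $P''$. Then $P''$ is much smaller than $P$ and has essentially the same value of $r_1$. By stability it must have a smaller value of $r_2$. Counting edges shows that this deficit is added to the advantage, which now appears on side $2$.

\begin{proof}
Write $P=(\Gamma,F)$. For a descendant $P'$ of $P$, let
\[
X_i(P')=(g_i-g_i')-\kappa(h_i-h_i').
\]
Since $h_i'\le h_i$ and $g_i'\ge0$, we always have $X_i(P')\le g_i\le1$. We prove the following claim.
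\begin{quote}
If $P'$ is a $j$-descendant of $P$ with $j<m+M$ and $X_i(P')>\eta$, then some $(j+1)$-descendant $P''$ of $P$ has $X_{3-i}(P'')\ge X_i(P')+\xi/2$.
\end{quote}
If the lemma were false, we could apply the claim $M$ times and reach an advantage greater than $M\xi/2\ge1$. So it is enough to prove the claim, and by symmetry we take $i=1$.

Let $P'=(\Gamma',F')$, and let $P''=(\Gamma'',F'')$ be a regularization of
\[
\bigl(\Gamma[V_1(\Gamma')],\ F[V_1(F')]\bigr).
\]
This is a $(j+1)$-descendant of $P$. Since $F$ is regular, $e(F'')\approx h_1'+a_1$. Since $\Gamma$ is regular, $e(\Gamma'')\lesssim v_1(\Gamma')+a_1+c_1$. Equivalently,
\begin{align}
e(F)-e(F'')&\approx h_1-h_1',\label{eq:F}\\
e(\Gamma)-e(\Gamma'')&\gtrsim(h_1-h_1')+(g_1-g_1').\label{eq:G}
\end{align}

We check two of the three conditions in~\eqref{eq:unstable} for $P''$. First, the right side of~\eqref{eq:G} equals $X_1(P')+(1+\kappa)(h_1-h_1')$, which exceeds $\eta$. Thus $e(\Gamma'')\le e(\Gamma)-\eta/2$.

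Second, $V_1(F'')\subseteq V_1(F')$, so $a_1''\ge e(F'')-h_1'\gtrsim a_1$. Together with~\eqref{eq:mono}, this gives
\[
r_1''=(1+\kappa)a_1''-(a_1''+c_1'')\ \gtrsim\ (1+\kappa)a_1-(a_1+c_1)=r_1 .
\]
In particular $r_1''\ge r_1-\xi$. Since $P$ is stable, the remaining condition must fail:
\begin{equation}\label{eq:r2}
r_2-r_2''>\xi .
\end{equation}

Now we compute the advantage on side $2$. Every pair satisfies $h_2=e(F)-a_2$ and $g_2=e(\Gamma)-e(F)-c_2$. By~\eqref{eq:F} and~\eqref{eq:G},
\begin{align*}
h_2-h_2''&\approx(h_1-h_1')-(a_2-a_2''),\\
g_2-g_2''&\gtrsim(g_1-g_1')-(c_2-c_2'').
\end{align*}
Therefore
\[
X_2(P'')\ \gtrsim\ X_1(P')+\kappa(a_2-a_2'')-(c_2-c_2'')\ =\ X_1(P')+(r_2-r_2'').
\]
The claim follows from~\eqref{eq:r2}.
\end{proof}

\subsection{The Search Succeeds}\label{sec:chain}

\begin{proposition}\label{prop:search}
Suppose that $G$ contains a nonempty consistent graph $H$ with
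\[
\Delta_i\,|V_i(H)|\le2\Lambda|H|\qquad\text{for }i=1,2 .
\]
Then $\textsc{Search}(G,\Delta_1,\Delta_2)$ returns a profitable set.
\end{proposition}

Assume for contradiction that the search fails. The proof takes up the rest of this subsection.

\subsubsection{The Chain of Pairs}

Let $P^{-1}$ be a regularization of $(G,H)$. Its first graph is a part of $G=G[V_1(G)]$, and so is $1$-derivable from $G$. For $t=0,\dots,K$, obtain $P^t$ from $P^{t-1}$ by Lemma~\ref{lem:stabilize}, with $\kappa=\kappa_t$ and $m=m_t$. We mark the parameters of $P^t$ with a superscript $t$; thus the superscript $-1$ below is an index. By the choice of $m^*$, Lemma~\ref{lem:round} applies to all these pairs and to their $2$-descendants.

The chain satisfies three inequalities. The first is given by Lemma~\ref{lem:stabilize}:
\begin{equation}\label{eq:pay}
c_i^{t-1}-c_i^t\ \ge\ \kappa_t\,(a_i^{t-1}-a_i^t)-4\eta\qquad(0\le t\le K,\ i=1,2).
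\end{equation}

For the second, let $1\le t\le K$. The pair $P^t$ is an $(m_{t-1}-M)$-descendant of the $(\kappa_{t-1},m_{t-1})$-stable pair $P^{t-1}$. Apply the Main Lemma on side $1$, and substitute $g_1=I+c_2$ and $h_1=J+a_2$:
\[
(I^{t-1}-I^t)+(c_2^{t-1}-c_2^t)\ \le\ \kappa_{t-1}(J^{t-1}-J^t)+\kappa_{t-1}(a_2^{t-1}-a_2^t)+\eta .
\]
Subtracting~\eqref{eq:pay} and dividing by $\kappa_{t-1}$, we get
\begin{equation}\label{eq:step}
J^{t-1}-J^t\ \ge\ \frac{I^{t-1}-I^t}{\kappa_{t-1}}-\frac{\eps}{1+\eps}\,(a_2^{t-1}-a_2^t)-\frac{5\eta}{\kappa_{t-1}} .
\end{equation}

For the third, let $0\le t\le K$, and let $P'$ be the star descendant of $P^t$ with center on side $2$. By Lemma~\ref{lem:star} and~\eqref{eq:ident}, we have $g_1^t-g_1'\gtrsim I^t$ and $h_1^t-h_1'\approx J^t$. Since $m_t\ge M+2$, the Main Lemma gives
\begin{equation}\label{eq:bottom}
I^t\ \le\ \kappa_tJ^t+2\eta .
\end{equation}

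\subsubsection{Consequences of Failure}

The hypothesis on $H$ gives $a_i^{-1}\gtrsim e(H)-v_i(H)\gtrsim\log\Delta_i$ for both $i$.

Apply Lemma~\ref{lem:round} to the star descendant $P'$ of $P^{-1}$ with center on side $i$. It has $I'=0$, $a'_{3-i}=0$ and $\log\Delta_i-a_i'\lesssim0$. So the maximum in that lemma must come from the other side, and $\log\Delta_{3-i}\gtrsim A$. This holds for both values of $i$.

Next, use~\eqref{eq:pay} with $t=0$. Since $\kappa_0=1/\eps$, $c_i^{-1}\le1$ and $c_i^0\gtrsim0$, we get $a_i^{-1}-a_i^0\le3\eps/2$. It follows that $a_i^0\gtrsim\log\Delta_i-3\eps/2$.

Let $u_i(t)=a_i^0-a_i^t$ be the degree lost on side $i$ between $P^0$ and $P^t$. The preceding estimates and Lemma~\ref{lem:round} give, for $i=1,2$ and $0\le t\le K$,
\begin{equation}\label{eq:fail}
a_i^0\ge A-2\eps\qquad\text{and}\qquad I^t+\max\{u_1(t),u_2(t)\}\ge A-2\eps .
\end{equation}

By~\eqref{eq:mono}, the losses are nondecreasing up to $o(1)$. We replace them by exactly monotone versions:
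\[
\bar u_i(t)=\max_{0\le s\le t}u_i(s)\approx u_i(t),\qquad L_t=\max\{\bar u_1(t),\bar u_2(t)\}.
\]
Put $B=A-4\eps=2-\sqrt3+\eps$. By~\eqref{eq:fail},
\begin{equation}\label{eq:IL}
I^t\ge B-L_t\qquad(0\le t\le K).
\end{equation}
We have $L_0=0$. At the other end, \eqref{eq:bottom} gives $I^K\le\eps+2\eta\le2\eps$, so $L_K\ge B$ by~\eqref{eq:fail}. Let $T$ be the last index with $L_T<B$. Then $0\le T<K$.

\subsubsection{Summing over the Chain}

Put $\kappa_{K+1}=0$, and define step functions $U_1,U_2$ on $(0,\infty)$ by
\[
U_i(\kappa)=\begin{cases}
0&\text{if }\kappa>\kappa_0,\\
\min\{B,\bar u_i(t)\}&\text{if }\kappa_{t+1}<\kappa\le\kappa_t,\ \ 0\le t\le K .
\end{cases}
\]
They are nonincreasing and take values in $[0,B]$. Let
\[
C=\max_i\int_0^\infty U_i(\kappa)\,d\kappa,\qquad
Z=\int_0^\infty\frac{B-\max\{U_1(\kappa),U_2(\kappa)\}}{\kappa^2}\,d\kappa .
\]
We have $C>0$ because $L_K\ge B$. Lemma~\ref{lem:ineq} gives $ZC\ge3B^2/4$, and so
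\begin{equation}\label{eq:ZC}
Z+C\ge\sqrt3\,B .
\end{equation}
We now bound $C$ in terms of $c_1^0,c_2^0$, and $Z$ in terms of $J^0$.

Summation by parts and~\eqref{eq:pay} give
\[
\int_0^\infty U_i\ \lesssim\ \sum_{t=1}^Ku_i(t)(\kappa_t-\kappa_{t+1})
=\sum_{t=1}^K\kappa_t\,(a_i^{t-1}-a_i^t)\ \le\ c_i^0-c_i^K+4K\eta .
\]
Since $c_i^K\gtrsim0$, we conclude that
\begin{equation}\label{eq:C}
\max_ic_i^0\ \ge\ C-\eps .
\end{equation}

Next, add up~\eqref{eq:step} for $t=1,\dots,T$, and bound $J^T$ from below by~\eqref{eq:bottom}. The terms involving $a_2$ telescope and cost at most $\eps$. The terms involving $\eta$ cost at most $(5K+2)\eta/\kappa_K\le\eps$. Hence
\begin{align*}
J^0&\ \ge\ \sum_{t=1}^T\frac{I^{t-1}-I^t}{\kappa_{t-1}}+\frac{I^T}{\kappa_T}-2\eps\\
&\ =\ \frac{I^0}{\kappa_0}+\sum_{t=1}^TI^t\Bigl(\frac1{\kappa_t}-\frac1{\kappa_{t-1}}\Bigr)-2\eps\\
(\text{by }\eqref{eq:IL})\qquad&\ \ge\ \frac{B}{\kappa_0}+\sum_{t=1}^T(B-L_t)\Bigl(\frac1{\kappa_t}-\frac1{\kappa_{t-1}}\Bigr)-2\eps .
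\end{align*}
The integrand of $Z$ vanishes for $\kappa\le\kappa_{T+1}$, and $L_0=0$. So
\[
Z=\frac B{\kappa_1}+\sum_{t=1}^T(B-L_t)\Bigl(\frac1{\kappa_{t+1}}-\frac1{\kappa_t}\Bigr).
\]
Since $1/\kappa_{t+1}=(1+\eps)/\kappa_t$ for $t<K$, comparing the last two displays gives
\begin{equation}\label{eq:Z}
J^0\ \ge\ \frac Z{1+\eps}-2\eps .
\end{equation}

Finally, apply the last relation in~\eqref{eq:ident} to $P^0$, on the side $i$ where $c_i^0$ is larger. By~\eqref{eq:fail}, both $I^0$ and $a_i^0$ are at least $B+2\eps$. Using~\eqref{eq:C}, \eqref{eq:Z} and then~\eqref{eq:ZC},
\[
1\ \ge\ J^0+I^0+a_i^0+c_i^0\ \ge\ \frac{Z}{1+\eps}+C+2B\ \ge\ \frac{(2+\sqrt3)B}{1+\eps}.
\]
Thus $B\le(1+\eps)(2-\sqrt3)$. This contradicts $B=2-\sqrt3+\eps$, and Proposition~\ref{prop:search} is proved. \qed

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:global}

Let $G$ be a nonempty graph. For each choice of $\Delta_1,\Delta_2\in[n]$, we run the following loop on a fresh copy of $G$. Call $\textsc{Search}$ on the current graph. If it returns a set $W$, record $W$, delete every edge touching any vertex of a variable used by $W$, and repeat. When the search fails, form the union of the recorded sets. We output the best union over all choices of $\Delta_1,\Delta_2$.

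A returned set is nonempty and uses only variables that still touch an edge. So the loop has at most $n$ successful rounds, and each union is consistent. The values of $N$, $\Lambda$ and $\theta$ stay fixed throughout.

Take a consistent subgraph of $G$ with $\opt(G)$ edges, and let $H$ be its largest part. Then $H$ is regular and $|H|\ge\opt(G)/\Lambda$. Consider the run in which $\Delta_i$ is the maximum degree of $H$ on side $i$. By regularity, $\Delta_i|V_i(H)|\le\Lambda|H|$.

Let $\Pi$ be the total price of the sets recorded in this run. Deleting a variable on side $i$ removes at most $\Delta_i$ edges of $H$. Hence the subgraph $H'\subseteq H$ that remains at the end has at least $|H|-\Pi$ edges. If $\Pi\le|H|/2$, then $\Delta_i|V_i(H')|\le2\Lambda|H'|$ for both $i$, and by Proposition~\ref{prop:search} the last search could not have failed. Therefore $\Pi>|H|/2$.

The recorded sets are disjoint and profitable. So their union contains at least
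\[
\theta\,\Pi\ \ge\ \frac{N^{-A}}{4\Lambda}\,\opt(G)
\]
edges of $G$. By Lemma~\ref{lem:reduce}, we obtain the ratio $\Omega(N^{-(2-\sqrt3)-6\eps})$ for \csp{2}. Apart from reading the input, the running time is $N^{O(m^*)}$. Replacing $\eps$ by $\eps/6$ proves the theorem. \qed

\section{Approximation Algorithm for \csp{k}}\label{sec:k}

We use the extension lemma of Manurangsi, Nakkiran and Trevisan, in the case where the smaller arity is $2$.

\begin{lemma}[{\cite[Section 4 of the arXiv version]{MNT}}]\label{lem:ext}
Let $k\ge3$. An instance of \csp{k} can be transformed in polynomial time into an instance of \csp{2} with the same variables and alphabet, with the following property. From an assignment achieving ratio $\rho$ on the new instance, one can sample in polynomial time an assignment achieving expected ratio $\Omega(\rho/R^{k-2})$ on the original instance. The implied constant is absolute.
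\end{lemma}

In~\cite{MNT} the lemma is stated for ratios depending only on $R$. Its proof makes a single call on an instance with the same variables, and so gives the form above.

\begin{proof}[Proof of Theorem~\ref{thm:k}]
The transformation in Lemma~\ref{lem:ext} does not change $N$. Apply Theorem~\ref{thm:main} to the new instance, and sample an assignment as in the lemma.
\end{proof}

\section{Conclusions and Open Questions}\label{sec:open}

The main question is whether \csp{2} admits the ratio $N^{-1/4-\eps}$. If $U_1=U_2$, the Cauchy--Schwarz inequality improves the bound in Lemma~\ref{lem:ineq} to $B^2/C$, and our proof then gives the exponent $1/4$. So the whole loss comes from the possibility that the two sides lose degree at different rates. Lemma~\ref{lem:ineq} itself is tight, but we know of no instance whose chain of stable pairs realizes the extremal functions. It would be equally interesting to find an integrality gap showing that the restriction to one value per variable makes the problem harder than \textsc{Densest $k$-Subgraph}.

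Our running time is $N^{O(m^*)}$, and $m^*$ is exponential in $\eps^{-1}\ln^2(1/\eps)$. The algorithm of~\cite{BCCFV10} takes time $N^{O(1/\eps)}$. Can the same dependence be achieved here?

Finally, Theorem~\ref{thm:k} treats all but two variables of each constraint at random, and a direct analysis of hypergraphs should do better. We also do not know whether our method improves the cube-root approximation of~\cite{CHK11} for the minimization problem \textsc{Min-Rep}.

\appendix

\section{Proofs of Preliminary Results}\label{sec:app}

\subsection{Proof of Lemma~\ref{lem:reduce}}

Join two vertices $(x,\alpha)$ and $(y,\beta)$, with $x\ne y$, by an edge. Its weight is the total weight of the constraints on $\{x,y\}$ satisfied by these two values. The value of an assignment is then the weight of the edges inside the corresponding consistent set.

Let $\omega$ be the largest edge weight; we may assume $\omega>0$. The optimum is at least $\omega$. A consistent set contains at most $n^2/2$ edges, so the edges lighter than $\omega/n^2$ contribute at most half of the optimum. Discard them, and divide the rest into $O(\log_2n)$ classes, within each of which the weights differ by a factor of at most $2$.

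Number the variables in binary. Each of the $\lceil\log_2n\rceil$ bit positions divides the variables into two sides, and any two variables are separated by some position. For every weight class and every position, form the unweighted graph of the edges in that class that cross between the sides.

There are $O((\log_2n)^2)$ such graphs, and together they cover all remaining edges. So in one of them, the edges inside the optimal assignment carry an $\Omega(1/(\log_2n)^2)$ fraction of the optimum. Run the given algorithm on every graph, extend each answer arbitrarily to an assignment, and return the best. \qed

\subsection{Proof of Lemma~\ref{lem:partition}}

We show how to find a regular subgraph with at least $|\Gamma|/(2b^4)$ edges in any nonempty graph $\Gamma$. Removing it and repeating exhausts the graph within $2b^4\ln(N^2)+1\le\Lambda$ rounds.

Each integer between $1$ and $N$ lies in one of $b$ intervals $[2^j,2^{j+1})$. Classify the edges of $\Gamma$ by the intervals containing the degrees of their two endpoints, and let $\Gamma_1$ be a largest class. Then $|\Gamma_1|\ge|\Gamma|/b^2$. The vertices of $V_i(\Gamma_1)$ have their $\Gamma$-degrees in some interval $[D_i,2D_i)$, so
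\[
|V_i(\Gamma_1)|\le|\Gamma|/D_i .
\]

Classify the edges of $\Gamma_1$ by the intervals containing the sizes of the lists, in $\Gamma_1$, of their two variables. Let $\Gamma_2$ be a largest class, so $|\Gamma_2|\ge|\Gamma|/b^4$. If the interval on side $i$ is $[\ell_i,2\ell_i)$, then at most $|\Gamma|/(D_i\ell_i)$ variables on that side occur in $\Gamma_2$.

Starting from $\Gamma_2$, repeatedly delete any vertex on either side $i$ whose current degree is positive and less than $D_i/(4b^4)$. This removes at most $|\Gamma|/(4b^4)$ edges on account of each side. The remaining graph $\Gamma_3$ therefore has at least $|\Gamma|/(2b^4)$ edges.

The degrees of $\Gamma_3$ on side $i$ lie in $[D_i/(4b^4),2D_i)$, which gives the first condition of regularity. Also $|V_i(\Gamma_3)|\ge|\Gamma_3|/(2D_i)\ge|\Gamma|/(4b^4D_i)$. So the nonempty lists on side $i$ have average size at least $\ell_i/(4b^4)$, while each has size less than $2\ell_i$. This gives the second condition. \qed

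\subsection{Proof of Lemma~\ref{lem:ineq}}

Replacing $U_i(\kappa)$ by $U_i(\kappa C/B)/B$, we may assume that $B=C=1$. Apart from its values at the jumps, $U_i$ is then the tail function $\kappa\mapsto\Pr[\tau_i>\kappa]$ of a finitely supported random variable $\tau_i\ge0$ with mean at most $1$.

The distributions with a given mean on a given finite set form a polytope, and its vertices are supported on at most two points. The integrand is concave in each $U_i$ when the other is fixed. So it is enough to treat the case in which each $\tau_i$ takes at most two values.

Let $f_i:(0,1)\to[0,\infty)$ be a nonincreasing function with the distribution of $\tau_i$. Then $\int f_i\le1$. For almost every $\kappa$, the quantity $1-\max\{U_1(\kappa),U_2(\kappa)\}$ is the measure of the set on which $\max\{f_1,f_2\}\le\kappa$. By Fubini's theorem, the integral to be bounded equals
\[
S=\int_0^1\frac{dz}{\max\{f_1(z),f_2(z)\}} .
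\]
We must show that $S\ge3/4$.

By symmetry, assume that $\min f_2\le\min f_1$. If $f_2\le f_1$ almost everywhere, then $S\ge1$ by Jensen's inequality. Otherwise $f_2$ takes its larger value on an interval $(0,s)$ with $s<1$. Up to endpoints, the set where $f_2>f_1$ is an interval $(w,s)$ with $0\le w<s$. On this interval $f_2\le1/s$, so it contributes at least $s(s-w)$ to $S$.

Let $\beta$ be the average of $f_1$ on $(s,1)$. If $\beta=0$ then $S=\infty$, so assume $\beta>0$. Since $f_1$ is nonincreasing, $\int_w^1f_1\ge(1-w)\beta$, and hence $\int_0^wf_1\le1-(1-w)\beta$. By the Cauchy--Schwarz inequality, the intervals $(0,w)$ and $(s,1)$ together contribute at least
\[
\frac{w^2}{1-(1-w)\beta}+\frac{(1-s)(1-w)}{(1-w)\beta}\ \ge\ \Bigl(w+\sqrt{(1-s)(1-w)}\Bigr)^2 .
\]
When $w=0$ the first term is omitted, and the inequality holds because $\beta\le1$.

Since $w<s$, the square root is at least $1-s$. Therefore
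\[
S\ \ge\ w^2+2w(1-s)+(1-s)(1-w)+s(s-w)\ =\ (s-w)^2-(s-w)+1\ \ge\ \frac34 .
\]
Equality holds when $f_1\equiv1$ and $f_2$ equals $2$ on $(0,\frac12)$ and $0$ elsewhere. \qed

\end{document}
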